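\documentclass[12pt,oneside]{amsart}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb}

\newcommand{\FF}{\mathbb{F}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\tmix}{t_{\textsc{mix}}}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Cutoff for random reversible circuits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Compose random gates, each of which adds to one of $n$ bits a random Boolean function of two other bits. How many gates are needed before the images of any $k$ distinct inputs look like $k$ uniformly chosen distinct strings? This question goes back to Gowers (1996), and its answer was known up to a factor polylogarithmic in $nk$. We answer it asymptotically for $n^{1+\Omega(1)}\le k\le 2^{n^{o(1)}}$. The total-variation distance to uniformity falls abruptly from $1$ to $0$ after $2nk/(3\log_2 n)$ gates, which is the time at which the information carried by the circuit reaches the entropy of its target distribution.
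\end{abstract}

\maketitle

\section{Introduction}

\subsection{Setting.}
A \emph{gate} on $n$ \emph{wires} is specified by three distinct wires $i,j,l\in[n]$ and a \emph{label} $h\colon\FF_2^2\to\FF_2$. It is the involution of $\FF_2^n$ which performs the update
$$x_i\ \leftarrow\ x_i+h(x_j,x_l).$$
We call $i$ the \emph{target}, and $j,l$ the first and second \emph{controls}. A \emph{random gate} is obtained by choosing $(i,j,l,h)$ uniformly.

Let $\Omega$ be the set of $n\times k$ binary matrices with distinct columns. A gate acts on $\Omega$ by acting on every column. Independent random gates $g_1,g_2,\ldots$ thus define a Markov chain
$$X(t):=g_t\cdots g_1X(0).$$
Its transition matrix $P$ is symmetric, so the uniform law $\pi$ on $\Omega$ is stationary. We set
$$\cD(t):=\max_{x\in\Omega}\|P^t(x,\cdot)-\pi\|_{\textsc{tv}},\qquad \tmix(\varepsilon):=\min\{t\colon\cD(t)\le\varepsilon\}.$$
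In the language of computer science, $\tmix(\varepsilon)$ is the number of gates that a random reversible circuit needs in order to compute an \emph{$\varepsilon$-approximately $k$-wise independent permutation}. Throughout, $\log$ is the logarithm in base $2$ and $\ln$ is the natural one.

\subsection{Result.}
Write $e(h)$ for the number of variables on which the label $h$ really depends. Ten of the sixteen labels have $e(h)=2$, four have $e(h)=1$, and two have $e(h)=0$. The mean of $e(h)$ is therefore $3/2$, and we define
\begin{equation}\label{def:tstar}
t_\star:=\frac{nk}{\frac32\log n}.
\end{equation}

\begin{theorem}[Cutoff for random reversible circuits]\label{thm:main}
For all $\varepsilon,\eta\in(0,1)$ there is $c>0$ such that, if $n$ is large enough and
\begin{equation}\label{assume:k}
n^{1+\eta}\le k\le 2^{n^c},
\end{equation}
then
$$\cD\left(\lfloor(1-\eta)t_\star\rfloor\right)\ge1-\varepsilon\qquad\textrm{and}\qquad\cD\left(\lceil(1+\eta)t_\star\rceil\right)\le\varepsilon.$$
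In particular, if $k\ge n^{1+\eta}$ for a fixed $\eta>0$ and $\log k=n^{o(1)}$, then for every $\varepsilon\in(0,1)$,
$$\frac{\tmix(\varepsilon)}{t_\star}\xrightarrow[n\to\infty]{}1.$$
\end{theorem}

\subsection{Comments.}
The numerator in (\ref{def:tstar}) is the entropy of $\pi$, up to $o(1)$. The denominator is the information that one gate adds to a long circuit. Naming the wires that a gate really uses costs $(e(h)+1)\log n$ bits. About $\log n$ of these bits are lost, because the gate commutes with the next $\Theta(n)$ gates and its exact position is forgotten. The theorem says that, to first order, nothing else is lost until the state space is full. Note that $t_\star=o(nk)$: far fewer than one gate per output bit is needed.

\begin{remark}[Other circuits]
The counting bound (\ref{eq:count}) below shows that no probability distribution on circuits made of these gates can be approximately $k$-wise independent with fewer than $(\frac34-o(1))t_\star$ gates. Choosing the gates independently and uniformly is therefore optimal up to a factor of at most $4/3$.
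\end{remark}

\begin{remark}[What is not proved]
We do not determine the cutoff window. The ranges $k\le n^{1+o(1)}$ and $k=2^{\Theta(n)}$ are not covered either. The lower restriction in (\ref{assume:k}) comes from the last stages of the proof. The upper one comes from our use of sub-circuits that are shallow enough to be trees.
\end{remark}

\subsection{Related work.}
Gowers \cite{Go} proved that a number of gates polynomial in $n$ and $k$ suffices. Write $\tilde O$ for a bound that holds up to powers of $\log(nk)$, and fix $\varepsilon$. Hoory, Magen, Myers and Rackoff \cite{HMMR} obtained $\tilde O(n^3k^3)$, and Brodsky and Hoory \cite{BH} obtained $\tilde O(n^2k^2)$ for $k\le2^{n/50}$. Better spectral gaps were found by He and O'Donnell \cite{HO} and by Chen, Haah, Haferkamp, Liu, Metger and Tan \cite{CHH}. The best upper bound on $\tmix$ that we know of is due to Gretta, He and Pelecanos \cite{GHP}, who proved $\tilde O(nk)$ for $k\le 2^{n/50}$ by means of logarithmic Sobolev inequalities. As far as we know, neither the order of $\tmix$ nor cutoff had been established in the range (\ref{assume:k}). We use \cite{GHP}, for two and four strings only, and \cite{CHH} as inputs.

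If only the label $h(x,y)=x$ is allowed, one gets the transvection walk. Ben-Hamou \cite{Be} bounded its mixing time by $O(n^2\log n)$, and Pillai and Smith \cite{PS} bounded that of $k$ of its columns by $O(nk\log n)$. Our lower bound adapts an argument by which Christofides \cite{Ch} counted products of row operations.

The principle behind our proof is that of Ben-Hamou and Salez \cite{BS} for non-backtracking walks on random graphs; see also \cite{BLPS,BCS}. Mixing occurs when the information content of a typical trajectory reaches the logarithm of the number of states. To prove this, one separates heavy from light contributions, and exposes the environment in stages so that its tree-like part is handled with fresh randomness. In \cite{BS} the environment is a random pairing. Here the graph is deterministic, and the most recent gates take over that role.

Several other ingredients are borrowed. Inequality (\ref{eq:KV}) is due to Kaimanovich and Vershik \cite{KV}. Bounding decoding errors by Bhattacharyya coefficients is classical \cite{Ga}. Small-bias distributions were introduced in \cite{NN}, and the Fourier coefficients of random formulas built from sums and products were studied by Savick\'y \cite{Sa}.

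\section{Proof outline}

The lower bound is a counting argument (Section \ref{sec:lower}). For the upper bound, we show that the entropy of $X(t)$ grows by almost $\frac32\log n$ per step for as long as its law is far from flat. This amounts to showing that the controls of a new gate can be recovered from the state that it produces.

For an arbitrary law this is false, and we must use the fact that the current state $X=MY$ has just gone through a random circuit $M$ of small depth. Recovery would be possible if $M$ were known. However, revealing $M$ costs about $n\log^2n$ bits, while the gate carries only $O(\log n)$.

We overcome this by replacing the gate with a batch of $n^{1+\gamma}$ \emph{commuting} gates. By the Kaimanovich--Vershik inequality, the entropy gained per gate of the batch is a lower bound on the entropy gained by a single gate. The batch is so large that the cost of revealing $M$ becomes negligible.

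Once $M$ is known, we explore it backwards from the wires of the batch, and find disjoint trees. The tree of a target copies the effect of the batch onto many rows of $Y$, and one of these rows is hard to modify unnoticed. The tree of a control computes a random formula, whose values on the $k$ columns have small bias. Together, these facts allow the batch to be decoded.

This brings the entropy to within $\delta nk$ of its maximum, where $\delta$ is a small negative power of $n$. The spectral gap, which is about $1/n$, is much too small to remove such a deficit in time $o(t_\star)$. We use a second decoding argument, which is less efficient than the first but applies to far smaller deficits. The spectral gap is invoked only at the very end.

\subsection*{Conventions.}
Fix $\varepsilon,\eta\in(0,1)$, assume (\ref{assume:k}), and set
$$\gamma:=\frac{\varepsilon\eta}{1000},\qquad L:=\log n,\qquad\delta:=n^{-\gamma/20},\qquad\ell:=\lceil n^{1+2c}\rceil.$$
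We take $c:=\min\{10^{-5}\gamma,\eta/(10A)\}$, where $A\ge1$ is the absolute constant in (\ref{eq:gap}) below. All $o(1)$ terms refer to $n\to\infty$ and are uniform in the remaining parameters.

The rows $X_1,\ldots,X_n$ of a matrix $X$ belong to the algebra $\bA:=\FF_2^k$, with pointwise product. We write $H$ for entropy in bits. Given a law $\mu$ on $\Omega$, a state $y$ is \emph{$\Delta$-heavy} if $\mu(y)>2^{\Delta-nk}$, and $p_\Delta(\mu)$ is the total mass of such states. We call $\mu$ \emph{$\Delta$-flat} if $p_\Delta(\mu)=0$. The initial state is arbitrary, and $\mu_t$ denotes the law of $X(t)$.

\section{The lower bound}\label{sec:lower}

The \emph{support} of a gate consists of its target and of the controls on which its label depends. We identify gates that have the same target and the same action, and we give a gate the weight $n^{-e(h)}$. For each $e\in\{0,1,2\}$, at most $48n^e$ gates with $e(h)=e$ have a given wire in their support. Hence the total weight of the gates through a given wire is at most $144$.

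Arrange a sequence of $t$ gates into layers. Each gate goes just after the last layer that contains an earlier gate whose support meets its own, or into the first layer if there is no such gate. Gates in a common layer have disjoint supports, and the layers determine the product. Moreover, each gate outside the first layer meets the support of the preceding layer. The total weight of the arrangements with layer sizes $r_1,\ldots,r_s$ is thus at most
$$\frac{(144n)^{r_1}}{r_1!}\prod_{a=2}^s\frac{(432r_{a-1})^{r_a}}{r_a!}\le432^t\exp(n+t),$$
where the weight of an arrangement is the product of the weights of its gates. There are at most $2^t$ choices for the sizes, so
\begin{equation}\label{eq:count}
\#\Big\{g_t\cdots g_1\colon\sum_{u\le t}e(h_u)\le E\Big\}\le\exp(n)\,2400^t\,n^E.
\end{equation}

Take $t\le(1-\gamma)t_\star$ and $E=\frac32(1-\frac\gamma2)t_\star$. By the law of large numbers and (\ref{eq:count}), $X(t)$ lies with probability $1-o(1)$ in a fixed set of size at most $2^{(1-\gamma/3)nk}$. Since $|\Omega|=(1-o(1))2^{nk}$ and $\delta\to0$, we get
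\begin{equation}\label{eq:lower}
\cD(t)=1-o(1)\quad\textrm{and}\quad p_{\delta nk}(\mu_t)=1-o(1)\qquad\textrm{for all }t\le(1-\gamma)t_\star.
\end{equation}
As $\gamma<\eta$, this proves the first half of Theorem \ref{thm:main}.

\section{The upper bound}

We rely on two known results.

First, by \cite{GHP}, the chains with $k=2$ and $k=4$ satisfy $\tmix(1/4)\le n(\log n)^{O(1)}$. Their distance to equilibrium after $\lfloor\ell/2\rfloor$ steps is therefore at most $2^{-n^{3c/2}}$. Call a state \emph{separated} if any two of its columns differ in at least $n/4$ rows. A union bound over pairs of columns gives, from any initial state,
\begin{equation}\label{eq:separated}
\PP\left(X(t)\textrm{ is separated}\right)=1-o(1)\qquad\textrm{for }t\ge\ell.
\end{equation}
Reversible chains satisfy $P^{2t}(x,y)\ge(1-2\cD(t))^2\pi(y)$ when $\cD(t)\le1/2$; see \cite[Lemma 6.17]{LP}. Hence, if $M$ is a product of at least $\ell$ random gates, $j\in\{2,4\}$, and $x,y$ are $j$-tuples of distinct strings, then
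\begin{equation}\label{eq:four}
\PP(Mx=y)\ge(1-o(1))2^{-jn}.
\end{equation}

Second, by \cite{CHH}, there are absolute constants $A\ge1$ and $a_0>0$ such that for $k\le2^{a_0n}$ and large $n$,
\begin{equation}\label{eq:gap}
\mathrm{gap}(P)\ge\frac1{n(\log nk)^A}.
\end{equation}
The bound is stated there for uniformly random permutations of the eight values of three random wires. Each such permutation is a product of boundedly many of our gates on the same wires, so it transfers to $P$ by comparison of Dirichlet forms. Averaging over the label produces an orthogonal projection, so $P$ has no negative eigenvalue.

The upper bound rests on two estimates of entropy growth. The first has the right constant. The second is weaker, but holds much closer to equilibrium.

\begin{proposition}[Growth at the full rate]\label{pr:sharp}
Let $\rho:=\lceil\gamma n\ln n\rceil$. For all $t\ge\ell$,
$$H(\mu_{t+\rho+1})-H(\mu_{t+\rho})\ge\tfrac32(1-31\gamma)L\left(p_{\delta nk}(\mu_t)-o(1)\right).$$
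\end{proposition}

\begin{proposition}[Growth near equilibrium]\label{pr:near}
Let $\Delta\ge n^{1+\eta/4}$ and
$$\tau:=\left\lfloor\min\left\{\frac{n^{1-2100c}}3,\frac\Delta{100n}\right\}\right\rfloor.$$
For every law $\mu$ on $\Omega$,
$$H(\mu P^{2\ell})-H(\mu)\ge\tau\left(p_\Delta(\mu)-o(1)\right).$$
\end{proposition}

We first deduce the second half of Theorem \ref{thm:main}. Sum Proposition \ref{pr:sharp} over $\ell\le t\le(1+\eta/2)t_\star$. The total gain is at most $nk$, and $\ell=o(t_\star)$. In view of (\ref{eq:lower}),
$$\sum_{(1-\gamma)t_\star<t\le(1+\eta/2)t_\star}p_{\delta nk}(\mu_t)\le\left(\frac1{1-31\gamma}-(1-\gamma)+o(1)\right)t_\star\le40\gamma t_\star.$$
So some $t\le(1+\eta/2)t_\star$ has $p_{\delta nk}(\mu_t)\le\varepsilon/2$. Conditioning away the heavy states shows that $\mu_t$ is within distance $\varepsilon/2$ of a $\Delta_0$-flat law, where $\Delta_0:=\delta nk+1$. It remains to prove that a $\Delta_0$-flat law comes within distance $o(1)$ of $\pi$ in $o(t_\star)$ steps.

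Let $\mu$ be $\Delta'$-flat with $\Delta'\le\Delta_0$, and let $n^{1+\eta/4}\le\Delta\le\Delta'$. The entropy of $\mu$ can increase by at most $\Delta'$. Apply Proposition \ref{pr:near} to $\lceil L\Delta'/\tau\rceil$ consecutive periods of length $2\ell$. At the start of one of them we must have $p_\Delta=o(1)$, and the law is then within distance $o(1)$ of a $(\Delta+1)$-flat one. This takes
$$O\left(L\,n^{2102c}\Delta_0\right)+O\left(L\,n^{2+2c}\Delta'/\Delta\right)$$
steps, and the second term can be omitted when $\Delta\ge n^2$. The first term is $o(t_\star)$ because $2102c<\gamma/20$. The second is $o(t_\star)$ if $\Delta'/\Delta\le2n^{\eta/4}$, because $k\ge n^{1+\eta}$.

We use this successively with $\Delta=n^3,n^{3-\eta/4},n^{3-2\eta/4},\ldots$, skipping the values for which the law is already $\Delta$-flat, and we stop at the first value not exceeding $n^{1+\eta/2}$. The number of stages is bounded. After $o(t_\star)$ steps, the law is thus within distance $o(1)$ of an $(n^{1+\eta/2}+1)$-flat one. The density of the latter with respect to $\pi$ is at most $2^{n^{1+\eta/2}+1}$. By (\ref{eq:gap}), a further $O(n^{2+\eta/2+\eta/10})=o(t_\star)$ steps bring it within distance $o(1)$ of $\pi$. This proves Theorem \ref{thm:main}.

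\section{The exposure process}\label{sec:exposure}

Let $150c\ln n\le R\le\frac1{100}\ln n$, and let $M$ be a circuit of $\lceil nR\rceil$ random gates. We attach increasing \emph{times} to the gates, namely the order statistics of independent uniform points of $[0,R]$. Independently of $M$, we are given a set of at most $n\exp(-14R)$ wires, called \emph{roots}. Some of the roots are declared to be \emph{sources}.

\subsection*{Cones.}
The \emph{cone} of a root $v$ is built by scanning the gates from last to first, starting with the set $\{v\}$. Whenever one of the three wires of a gate is in the current set, the gate joins the cone and its wires are added to the set. Let $K(v)$ be the final set. The root $v$ is \emph{clean} if:
\begin{enumerate}
\item each gate of the cone has exactly one wire in the set current when it is scanned;
\item $|K(v)|\le\exp(7R)$;
\item $K(v)$ is disjoint from $K(v')$ for every other root $v'$.
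\end{enumerate}
The cones of clean roots contain at most $n\exp(-7R)$ wires in total.

A clean cone is a tree. The output $\varphi_v\in\bA$ on wire $v$ is the sum of the input on $v$ and of one term $h(\psi,\psi')$ for each gate with target $v$, where $\psi,\psi'$ are the values of its controls at the time of the gate. These values decompose in the same way, and distinct terms involve disjoint sets of inputs and of labels.

\subsection*{Copies.}
A gate is a \emph{relay} if its label is $h(x,y)=x$. We define the \emph{copies} of a clean root $v$ during the scan. Initially $v$ is the only copy. When we meet a relay whose first control is a copy, its target becomes a copy. Copies have the following property.
\begin{equation}\label{eq:copies}
\parbox{0.85\textwidth}{Add vectors $u_v\in\bA$ to the outputs of some clean roots $v$, and run $M$ backwards. The input is unchanged outside the cones of these roots, and it changes by $u_v$ on every copy of $v$.}
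\end{equation}
Indeed, a discrepancy can only spread through the gates of these cones. When such a gate is undone, the two wires that it adds to the cone carry no discrepancy yet. So a wire can acquire a discrepancy only when it joins the cone, and keeps it afterwards. The target of a relay acquires the discrepancy of the first control.

\subsection*{Pieces.}
A wire is \emph{$0$-rich} if it is the target of a gate with time in $[0,100)$ whose first control has not been a target before. For $a\ge1$, a wire is \emph{$a$-rich} if it is the target of at least $16$ gates with times in $[100a,100(a+1))$ both of whose controls are $(a-1)$-rich. Put
$$a_\star:=\lceil cL\rceil+4,\qquad R_1:=100(a_\star+1),\qquad s:=L^{2/3},$$
so that $R_1+2s\le R$ for large $n$. A \emph{piece} of a clean root $v$ is a gate with time in $[R_1,R_1+s)$ such that:
\begin{itemize}
\item both of its controls are $a_\star$-rich;
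\item its target is the first control of a relay with target $v$ and time in $[R_1+s,R_1+2s)$.
\end{itemize}
A source is \emph{good} if it is clean and has at least $L^{5/4}$ pieces. Any other root is \emph{good} if it is clean and has at least $\exp(R/17)$ copies.

\subsection*{The two stages.}
In our applications, the joint law of $M$ and the roots is invariant under permutations of the wires. We may therefore generate them on a set of abstract wires, and then give these wires their \emph{names} in $[n]$ by an independent uniform permutation $\sigma$.

Call a label \emph{hidden} if its gate has time less than $R_1+s$ and lies in the cone of a clean source. The first stage reveals the \emph{shape}, meaning everything except $\sigma$ and the hidden labels. The shape determines which roots are good. Given the shape, $\sigma$ and the hidden labels are independent and uniform, and they are revealed in the second stage.

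Both propositions will be derived from the following four lemmas. We set
$$\beta:=(31/32)^{L^{5/4}}.$$

\begin{lemma}\label{lm:good}
Each root is good with probability $1-o(1)$.
\end{lemma}

\begin{lemma}\label{lm:bias}
Fix a shape and a good source $v$. Let the hidden labels be independent and uniform. Let the inputs on $K(v)$ be independent copies of a random $z\in\bA$, any two coordinates of which differ with probability at least $1/8$. Then every nonzero linear form $\lambda$ on $\bA$ satisfies
$$\big|\EE(-1)^{\lambda(\varphi_v)}\big|\le\beta.$$
\end{lemma}

\begin{lemma}\label{lm:large}
Let $Y$ have law $\mu$, and let $\sigma$ be an independent uniform permutation. Let $I\subseteq\Lambda$ be sets of wires with $|I|\ge n^{\gamma/17}$ and $|\Lambda|\le\delta n/100$. For $r\in\Lambda$, let $\nu_r$ be the conditional law of $Y_{\sigma(r)}$ given $\sigma$ and the rows outside $\sigma(\Lambda)$. With probability at least $p_{\delta nk}(\mu)-o(1)$, some $r\in I$ satisfies
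$$\nu_r(Y_{\sigma(r)})\ge2^{-(1-\delta/4)k}.$$
\end{lemma}

\begin{lemma}\label{lm:small}
Let $\Delta,\tau$ be as in Proposition \ref{pr:near}. Let $Y$ have law $\mu$, let $M'$ be a product of at least $\ell$ random gates, and let $i$ be a uniform wire, all independent. Put $X=M'Y$, and let $\nu$ be the conditional law of $X_i$ given $M'$, $i$ and the other rows of $X$. Then
$$\PP\left(Y\textrm{ is $\Delta$-heavy},\ \nu(X_i)<2^{3\tau-k}\right)=o(1).$$
\end{lemma}

We also record a Fourier identity. For $C\subseteq[k]$, let $\lambda_C(z)$ be the sum of the coordinates of $z$ in $C$. For $f\colon\bA\to\mathbb R$, put $\hat f(C):=2^{-k/2}\sum_zf(z)(-1)^{\lambda_C(z)}$. Any random $w\in\bA$ then satisfies
\begin{equation}\label{eq:fourier}
\EE\sum_zf(z)f(z+w)=\sum_C\hat f(C)^2\,\EE(-1)^{\lambda_C(w)}.
\end{equation}
If $\sum_zf(z)^2\le1$, then $\sum_C\hat f(C)^2\le1$, and each $\hat f(C)^2$ is at most $2^{-k}|\mathrm{supp}f|$.

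\section{Proof of Proposition \ref{pr:sharp}}

Write $Y=X(t)$, $X=X(t+\rho)=MY$ and $p=p_{\delta nk}(\mu_t)$. We use Section \ref{sec:exposure} with $R=\gamma\ln n$, and we set
$$q:=\lfloor n^{1-15\gamma}\rfloor,\qquad m:=\lceil n^{16\gamma}\rceil,\qquad b:=\lfloor n^{1-31\gamma}\rfloor.$$

Fix a label $h$. Choose uniformly a wire $i$ and two disjoint sets $B,B'$ of $b$ other wires. Let $g$ have target $i$, label $h$, and controls uniform in $B$ and $B'$. Define
$$G_h:=H(gX\mid i,B,B')-H(X)\ge0.$$
If $h$ is uniform, then $g$ is a random gate. Since conditioning reduces entropy, the increment in Proposition \ref{pr:sharp} is at least the average of $G_h$. It therefore suffices to prove that, when $e:=e(h)\ge1$,
\begin{equation}\label{eq:Gh}
G_h\ge(p-o(1))\,e\log b.
\end{equation}

\subsection*{Passing to a batch.}
Let $U,V$ be commuting random permutations of $\Omega$, with $U,V,X$ independent. The data processing inequality gives
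\begin{equation}\label{eq:KV}
H(UVX)-H(VX)=I(U;VUX)\le I(U;UX)=H(UX)-H(X).
\end{equation}

Choose uniformly disjoint sets of wires $T,B_1,B_1',\ldots,B_m,B_m'$, where $|T|=q$ and the others, called \emph{blocks}, have size $b$. Their elements are the roots, and the elements of the blocks are the sources. For each $i\in T$ and $a\in[m]$, take an independent gate with target $i$, label $h$, and controls uniform in $B_a$ and $B_a'$. These $qm$ gates commute. Calling their product $N$ and iterating (\ref{eq:KV}), we get
$$H(NX\mid T,\textrm{blocks})-H(X)\le qm\,G_h.$$

Call the pair $(i,a)$ \emph{active} if $i$ is good, at least half of the wires in each of $B_a,B_a'$ are good, and both controls of the corresponding gate are good. By Lemma \ref{lm:good} and Markov's inequality, each pair is active with probability $1-o(1)$.

Let $\cK$ consist of $M$, $\sigma$, $T$, the blocks, the set of active pairs and the gates of the other pairs. For an active pair, let $\omega_{ia}$ list the $e$ controls on which $h$ depends. Given $\cK$, the $\omega_{ia}$ are independent, and each is uniform on a set of size between $(b/2)^e$ and $b^e$. Write $\omega_i=(\omega_{ia})_a$, let $N'$ be the product of the active gates, and put $Y':=M^{-1}N'MY$.

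Given $\cK$, the states $NX$ and $Y'$ determine one another. Also, $H(X)\le H(Y)+O(nL^2)$, since $M$ has $\rho$ gates. Hence
\begin{equation}\label{eq:batch}
qm\,G_h\ \ge\ \sum_{i\in T}\big[H(\omega_i\mid\cK)-H(\omega_i\mid Y',\cK)\big]-O(nL^2).
\end{equation}
The last term is $o(qm)$, and $H(\omega_i\mid\cK)\ge(1-o(1))\,em\log b$. It remains to bound the entropy of $\omega_i$ given $Y'$ and $\cK$.

\subsection*{The decoder.}
Let $\Lambda$ be the union of the cones of the good roots in $T$, so that $|\Lambda|\le n^{1-7\gamma}\le\delta n/100$. Fix a good $i\in T$. The batch adds to its output the vector
$$u(\omega_i):=\sum_{a\colon(i,a)\textrm{ active}}h(\varphi_{j_a},\varphi_{l_a}),$$
where $j_a,l_a$ are the controls of the gate $(i,a)$. By (\ref{eq:copies}), $Y'$ agrees with $Y$ outside $\sigma(\Lambda)$. The cones of good sources avoid $\Lambda$, so the map $u(\cdot)$ can be computed from $Y'$ and $\cK$. Moreover, every copy $r$ of $i$ satisfies
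$$Y'_{\sigma(r)}=Y_{\sigma(r)}+u(\omega_i).$$

Let $\nu_r$ be as in Lemma \ref{lm:large}, and let $\nu_r^+$ be its restriction to the atoms of mass at least $2^{-(1-\delta/4)k}$. Given $r$, we estimate $\omega_i$ by a possible value $\tilde\omega$ which maximizes
$$\nu_r^+\big(Y'_{\sigma(r)}+u(\tilde\omega)\big).$$
Call $\tilde\omega$ \emph{far} if it differs from $\omega_i$ for at least $m':=mL^{-1/8}$ indices $a$. Let $S_i$ be the event that $i$ is good and that, for some copy $r$ of $i$, the estimate is not far.

On $S_i$, we can describe $\omega_i$ by giving $r$ and the corrections to the estimate, which takes $O(L+m'L)=o(mL)$ bits. Off $S_i$, we can describe it directly with $em\log b$ bits. Thus
$$H(\omega_i\mid Y',\cK)\le o(mL)+(1-\PP(S_i))\,em\log b.$$
By (\ref{eq:batch}), the bound (\ref{eq:Gh}) will follow once we show that $\PP(S_i)\ge p-o(1)$.

\subsection*{Far candidates are rejected.}
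By Lemmas \ref{lm:good} and \ref{lm:large}, with probability at least $p-o(1)$ the root $i$ is good and some copy $r$ has $\nu_r^+(Y_{\sigma(r)})>0$. By (\ref{eq:separated}), with probability $1-o(1)$ any two columns of $Y$ differ in at least $n/8$ rows outside $\sigma(\Lambda)$.

Condition on the shape, the active pairs, $\omega_i$, the names of the wires in $\Lambda$, and the rows of $Y$ outside $\sigma(\Lambda)$. Assume that these rows have the property just stated. The laws $\nu_r$ are now fixed, while the hidden labels and the remaining names are still uniform, and are independent of $Y_{\sigma(r)}$.

Fix a copy $r$ and a far candidate $\tilde\omega$. Set $w:=u(\omega_i)+u(\tilde\omega)$ and $f:=\sqrt{\nu_r^+}$. Then
\begin{equation}\label{eq:error}
\PP\left(\nu_r^+(Y_{\sigma(r)}+w)\ge\nu_r^+(Y_{\sigma(r)})>0\right)\le\EE\sum_zf(z)f(z+w).
\end{equation}
The vector $w$ depends on at most $4mn^{7\gamma}=o(\sqrt n)$ inputs, which are sampled without replacement from the rows outside $\sigma(\Lambda)$. The right-hand side of (\ref{eq:error}) is the mean of a nonnegative quantity, so sampling with replacement instead costs at most a factor $2$. After this change, the outputs $\varphi_v$ of the good sources are independent, and Lemma \ref{lm:bias} applies to each of them.

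Now $w$ is a sum of at least $m'$ independent terms of the form
$$w_a=h(\varphi_j,\varphi_l)+h(\varphi_{\tilde\jmath},\varphi_{\tilde l}),\qquad j,\tilde\jmath\in B_a,\quad l,\tilde l\in B_a'.$$
In each of them, the two pairs of controls differ in a coordinate on which $h$ depends. By symmetry, suppose that it is the first. Write $h(x,y)=h_0+h_1x+h_2y+h_3xy$, so that $(h_1,h_3)\ne(0,0)$. Then $w_a$ is the sum of $\varphi_j(h_1+h_3\varphi_l)$ and of terms that do not involve $\varphi_j$.

Given the other outputs, $\lambda_C(w_a)$ is a nonconstant affine function of $\varphi_j$, unless $h_1+h_3\varphi_l$ vanishes on $C$. By Lemma \ref{lm:bias} and Fourier inversion, this exception has probability at most $2^{-|C|}+\beta$. For $|C|>L^2$ we deduce that $|\EE(-1)^{\lambda_C(w_a)}|\le3\beta$, and hence that $|\EE(-1)^{\lambda_C(w)}|\le(3\beta)^{m'}$.

There are at most $(k+1)^{L^2}$ other sets $C$, and $|\mathrm{supp}f|\le2^{(1-\delta/4)k}$. By (\ref{eq:fourier}), the probability in (\ref{eq:error}) is at most
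$$2(3\beta)^{m'}+2(k+1)^{L^2}2^{-\delta k/4}\le2^{-\Omega(mL^{9/8})}.$$
There are at most $n^{2m+1}$ pairs $(r,\tilde\omega)$, so a union bound gives $o(1)$. Therefore $\PP(S_i)\ge p-o(1)$, as required.\qed

\section{Proof of Proposition \ref{pr:near}}

Let $Y$ have law $\mu$, and put $p=p_\Delta(\mu)$ and $R=150c\ln n$. We apply to $Y$, in this order, a circuit $M_0$ of $\ell$ random gates, a circuit $M$ of $\lceil nR\rceil$ random gates, and $\tau$ \emph{final} random gates $(i_u,j_u,l_u,h_u)$, $1\le u\le\tau$. This makes fewer than $2\ell$ gates. Entropy never decreases along the chain, so it suffices to bound the gain over these gates. Write $Z=M_0Y$ and $X=MZ$.

The wires of the final gates are the roots, and their first controls are the sources. Call $u$ \emph{active} if its three wires are used by no other final gate and if $i_u,j_u$ are good. Each $u$ is active with probability $1-o(1)$.

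For active $u$, let $\xi_u$ be the coefficient of the monomial $x$ in $h_u(x,y)$, and let $N_u$ be the map $x_{i_u}\leftarrow x_{i_u}+\xi_ux_{j_u}$. For other $u$, let $N_u$ be the identity. Let $\cK$ consist of all the data of the circuit except the bits $\xi_u$. Given $\cK$, these bits are independent and uniform, and the final state is a known bijective function of $N_\tau\cdots N_1X$.

Put $X^u:=N_{u-1}\cdots N_1X$, so that $H(X^1\mid\cK)=H(\mu)$. It is enough to show that for each $u$,
\begin{equation}\label{eq:onebit}
H(X^{u+1}\mid\cK)-H(X^u\mid\cK)\ge p-o(1).
\end{equation}

Suppose that $u$ is active. Let $\nu^u$ be the conditional law of row $i_u$ of $X^u$ given $\cK$ and the other rows, and let $\varphi$ be row $j_u$. The binary entropy of $\theta$ is at most $2\sqrt{\theta(1-\theta)}$. Consequently, the left-hand side of (\ref{eq:onebit}) is at least
\begin{equation}\label{eq:bhatt}
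\EE\Big[{\bf 1}_{(u\textrm{ active})}\Big(1-\sum_z\sqrt{\nu^u(z)\nu^u(z+\varphi)}\Big)\Big].
\end{equation}

\subsection*{The target is still predictable.}
Work conditionally on $\cK$. Let $\alpha$ and $\alpha^u$ be the laws of $X$ and $X^u$, and let a bar denote the deletion of row $i_u$. Clearly $\alpha^u(X^u)\ge2^{-\tau}\alpha(X)$. The maps $N_1,\ldots,N_{u-1}$ do not involve row $i_u$, and they act bijectively on the other rows. Hence $\EE[\bar\alpha^u(\bar X^u)/\bar\alpha(\bar X)]\le1$. With probability at least $1-2^{-\tau}$, it follows that
$$\nu^u(X^u_{i_u})=\frac{\alpha^u(X^u)}{\bar\alpha^u(\bar X^u)}\ge2^{-2\tau}\,\frac{\alpha(X)}{\bar\alpha(\bar X)}.$$
Applying Lemma \ref{lm:small} with $M'=MM_0$, we obtain
\begin{equation}\label{eq:still}
\PP\left(u\textrm{ is active},\ \nu^u(X^u_{i_u})\ge2^{\tau-k}\right)\ge p-o(1).
\end{equation}

\subsection*{The control is fresh.}
Consider the disjoint cones of the wires $i_v,j_v$, for $v$ active. A gate of $M$ outside these cones touches none of their roots, and it comes later than every cone gate with which it shares a wire. We may thus move all such gates to the end of $M$, and then past the maps $N_v$. The gates of $K(j_u)$ can also be moved past the other cones and past $N_1,\ldots,N_{u-1}$.

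In this way we write $X^u=WZ^u$. Here $Z^u$ is obtained from $Z$ by applying the cones other than $K(j_u)$ and then $N_1,\ldots,N_{u-1}$, while $W$ is a $\cK$-measurable circuit which does not touch $i_u$. So $\nu^u$ is also the conditional law of row $i_u$ of $Z^u$ given its other rows, and $\varphi$ is the output of the cone $K(j_u)$ on the rows of $Z^u$.

Condition on $M_0$, the shape, the names and labels in those other cones, and the rows of $Z^u$ other than $i_u$. This fixes $\nu^u$. The hidden labels of $K(j_u)$ are still uniform, and so are its names, among the rows not used by the other cones. On these rows $Z^u$ agrees with $Z$. By (\ref{eq:separated}), with probability $1-o(1)$ any two columns differ in at least $n/8$ of them.

Since $|K(j_u)|=o(\sqrt n)$, sampling the inputs with replacement changes their law by $o(1)$ in total variation. Lemma \ref{lm:bias} and (\ref{eq:fourier}) then give, under this conditioning,
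$$\EE\sum_z\sqrt{\nu^u(z)\nu^u(z+\varphi)}\le2^{-k}\Big(\sum_z\sqrt{\nu^u(z)}\Big)^2+\beta+o(1).$$
Let $\theta$ be the total $\nu^u$-mass of the atoms of mass at least $2^{\tau-k}$. Applying the Cauchy--Schwarz inequality separately to these atoms and to the others, we get
$$2^{-k/2}\sum_z\sqrt{\nu^u(z)}\le2^{-\tau/2}+\sqrt{1-\theta}.$$
Thus (\ref{eq:bhatt}) is at least $\EE[\theta\,{\bf 1}_{(u\textrm{ active})}]-o(1)$. By (\ref{eq:still}), this proves (\ref{eq:onebit}).\qed

\section{Proof of Lemma \ref{lm:good}}

A gate meets a given set $K$ with probability at most $3|K|/n$, and it then adds at most two wires. Each step of the scan therefore multiplies the expected size of a cone by at most $1+6/n$. So $\EE|K(v)|\le2\exp(6R)$, and condition (2) fails with probability at most $2\exp(-R)$.

While the current set has size at most $\exp(7R)$, a given gate violates (1) with probability $O(\exp(14R)/n^2)$. The cones of the other roots have expected total size at most $2n\exp(-8R)$, so a given gate joins one of them to that of $v$ with probability $O(\exp(-R)/n)$. Summing over the $\lceil nR\rceil$ gates shows that $v$ is clean with probability $1-o(1)$.

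Our timed gates can be coupled with a Poisson process of rate $n$ by adding or deleting $O(\sqrt{nR}\,L)$ independent gates, up to an event of probability $o(1)$. These gates miss the cone of $v$ with probability $1-o(1)$. By the estimates above, the cone can then be coupled, with probability $1-o(1)$, with the following branching process. Backwards in time, each wire is the target, the first control and the second control of a gate at rate $1$ each. The other two wires of every gate are new, and labels are independent and uniform.

In this process the copies form a Yule process of rate $1/16$. Their number is geometric with mean $\exp(R/16)$, so it exceeds $\exp(R/17)$ with probability $1-o(1)$.

A wire is $0$-rich with probability $1-\exp(-\int_0^{100}\exp(-t)\,dt)>1/2$. If wires are $(a-1)$-rich with probability at least $1/2$, then the number of gates that count towards $a$-richness dominates a Poisson variable of mean $25$. Such a variable is at least $16$ with probability more than $1/2$. By induction, wires are $a_\star$-rich with probability at least $1/2$.

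Finally, the number of relays with target $v$ and time in $[R_1+s,R_1+2s)$ is Poisson with mean $s/16$. Each of them independently supplies a Poisson number of pieces, with mean at least $s/4$. With probability $1-o(1)$ there are at least $s^2/100\ge L^{5/4}$ pieces.\qed

\section{Proof of Lemma \ref{lm:bias}}

Let $z_1,z_2,\ldots$ be independent copies of $z$. For a linear map $\lambda$ from $\bA$ to any $\FF_2$-vector space, let $\epsilon_d(\lambda)$ be the probability that $\lambda$ is not identically zero on the unital algebra generated by $z_1,\ldots,z_d$. Say that a random $\psi\in\bA$ has \emph{order} $d$ if
$$\PP(\lambda(\psi)\ne0)\ge\epsilon_d(\lambda)/4\qquad\textrm{for all such }\lambda.$$

We claim that if $\psi,\psi'$ are independent and have order $d$, then
\begin{equation}\label{eq:product}
\PP(\lambda(\psi\psi')\ne0)\ge\epsilon_{2d}(\lambda)/16.
\end{equation}
Let $\mathcal A$ and $\mathcal A'$ be the algebras generated by $z_1,\ldots,z_d$ and by $z_{d+1},\ldots,z_{2d}$, taken independent of $\psi,\psi'$. First condition on $\psi'$, and apply the definition to the map $x\mapsto\lambda(x\psi')$. Then condition on $\mathcal A$, and apply it to the vector-valued map $y\mapsto(\lambda(xy))_{x\in\mathcal A}$. This gives
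$$\PP(\lambda(\psi\psi')\ne0)\ge\tfrac14\PP\big(\lambda(\mathcal A\psi')\ne\{0\}\big)\ge\tfrac1{16}\PP\big(\lambda(\mathcal A\mathcal A')\ne\{0\}\big).$$
The products in $\mathcal A\mathcal A'$ span the algebra generated by $z_1,\ldots,z_{2d}$, which proves (\ref{eq:product}).

Next, consider a control of a gate in the cone, with time in $[100(a+1),R_1+s)$. We show by induction on $a\le a_\star$ that if this control is $a$-rich, then its value $\psi$ has order $2^a$. All labels on which $\psi$ depends are hidden.

For $a=0$, the value $\psi$ contains a term $h(z_1,\cdot)$, where $z_1$ is an input and $h$ is a uniform label that appears nowhere else. If $\lambda(1)\ne0$ or $\lambda(z_1)\ne0$, the corresponding coefficient of $h$ makes $\lambda(\psi)$ nonzero with conditional probability at least $1/2$.

For $a\ge1$, the value $\psi$ contains $16$ terms $h_g(\psi_g,\psi_g')$, where the $32$ arguments are independent and have order $2^{a-1}$. If some $\lambda(\psi_g\psi_g')$ is nonzero, the quadratic coefficient of $h_g$ makes $\lambda(\psi)$ nonzero with conditional probability at least $1/2$. Writing $\epsilon=\epsilon_{2^a}(\lambda)$ and using (\ref{eq:product}), we get
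$$\PP(\lambda(\psi)\ne0)\ge\tfrac12\big(1-(1-\epsilon/16)^{16}\big)\ge\epsilon/4.$$
This completes the induction.

Now let $\lambda$ be a nonzero linear form, and pick a coordinate whose indicator vector is not in its kernel. Put $d=2^{a_\star}\ge8\ln(2k)$. With probability at least $1-k(7/8)^d\ge1/2$, the vectors $z_1,\ldots,z_d$ distinguish this coordinate from all the others. Its indicator then lies in the algebra that they generate. Hence $\epsilon_{2d}(\lambda)\ge\epsilon_d(\lambda)\ge1/2$.

Through the relays, each piece $g$ contributes a summand $h_g(\psi_g,\psi_g')$ to $\varphi_v$, and $h_g$ appears nowhere else. Given everything but the labels of the pieces, $\lambda(\varphi_v)$ is therefore a uniform bit, unless $\lambda(\psi_g\psi_g')=0$ for every piece. These events are independent, and by (\ref{eq:product}) each has probability at most $31/32$. There are at least $L^{5/4}$ of them.\qed

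\section{Proof of Lemma \ref{lm:large}}

For $B\subseteq[n]$ and $w\notin B$, let $\mu(w|B)$ be the conditional probability of the observed row $Y_w$ given the observed rows in $B$. Call $w$ \emph{$B$-predictable} if $\mu(w|B)\ge2^{-(1-\delta/2)k}$. Number the abstract wires so that those of $\Lambda$ come last, and put $B_j:=\sigma(\{1,\ldots,j\})$ and $n':=n-|\Lambda|$. By the chain rule,
$$\mu(Y)=\prod_{j=0}^{n-1}\mu\big(\sigma(j+1)\,|\,B_j\big).$$

Condition on $Y$, and assume that it is $\delta nk$-heavy. Whatever $\sigma$ is, the row $\sigma(j+1)$ must then be $B_j$-predictable for at least $\delta n/2$ values of $j$, and so for at least $\delta n/3$ values of $j<n'$.

Reveal $\sigma$ one value at a time. Stop at the first $j<n'$ for which a fraction at least $\delta/4$ of the rows outside $B_j$ are $B_j$-predictable. Before this time, each new row is predictable with conditional probability less than $\delta/4$. The probability of never stopping is thus at most $\PP(\mathrm{Bin}(n,\delta/4)\ge\delta n/3)=o(1)$.

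When we stop, $\sigma(I)$ is a uniform subset of size $|I|$ of the rows outside $B_j$. It contains a $B_j$-predictable row, except with probability at most $(1-\delta/4)^{|I|}=o(1)$.

It remains to replace $B_j$ with $B_{n'}$. For fixed $\sigma$, $j\le n'$ and $r\in\Lambda$, averaging over $Y$ gives
$$\EE\left[\frac{\mu(\sigma(r)|B_j)}{\mu(\sigma(r)|B_{n'})}\right]\le1.$$
With probability at least $1-n^22^{-\delta k/4}$, all these ratios are at most $2^{\delta k/4}$. Since $\mu(\sigma(r)|B_{n'})=\nu_r(Y_{\sigma(r)})$, the lemma follows.\qed

\section{Proof of Lemma \ref{lm:small}}

Let $V=\FF_2^n$, and let $\iota$ be the conjugate by $M'$ of the flip of bit $i$, namely $\iota(x):=M'^{-1}(M'x+{\bf e}_i)$. This is a random involution of $V$ without fixed points. The \emph{$\iota$-class} $[y]_\iota$ of $y\in V^k$ consists of the $2^k$ matrices obtained by applying $\iota$ to some of the columns of $y$. With this notation,
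$$\nu(X_i)=\mu(Y)/\mu([Y]_\iota).$$

\subsection*{One column.}
Let $K$ be the symmetric Markov kernel on $V^2$ given by $(x,x')\mapsto(\iota x,\iota x')$. For distinct $x,x',y,y'$, summing (\ref{eq:four}) over the possible values of $(M'x,M'x')$ gives
$$\PP(\iota x=y,\ \iota x'=y')\ge(1-o(1))2^{-2n}.$$
Similarly, $\PP(\iota x=y)\ge(1-o(1))2^{-n}$ for $x\ne y$.

Let $K_0$ be the kernel which sends diagonal pairs to a uniform diagonal pair, and other pairs to a uniform off-diagonal pair. The symmetric matrix $K-K_0$ has absolute row sums $o(1)$, and hence operator norm $o(1)$. If $f\colon V\to\mathbb R$ has $\sum f=0$ and $\sum f^2=1$, it follows that
$$\EE\langle f,f\circ\iota\rangle^2=\langle f\otimes f,K(f\otimes f)\rangle\le\frac1{|V|}+\frac1{|V|(|V|-1)}+o(1)=o(1).$$
So there is $\zeta=o(1)$ such that, for every $f$ with $\sum f=0$,
\begin{equation}\label{eq:contract}
\PP\left(\big\|\tfrac12(f+f\circ\iota)\big\|^2>\tfrac34\|f\|^2\right)\le\zeta.
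\end{equation}

\subsection*{A reference walk.}
Let $\iota_1,\ldots,\iota_J$ be independent copies of $\iota$, where $J=20n$. Starting from a fixed $y\in V^k$, move at step $j$ to a uniform point of the current $\iota_j$-class. Given the involutions, the columns evolve independently, and the law of each is updated by $f\mapsto\frac12(f+f\circ\iota_j)$.

This map never increases the $\ell^2$ distance to the uniform law. By (\ref{eq:contract}), the following holds except on a set $\mathcal B$ of sequences $(\iota_j)$ of probability at most $k2^J\zeta^{J/2}$: for every column, at least $J/2$ steps multiply the squared distance by $3/4$ or less. That squared distance then ends below $(3/4)^{10n}\le2^{-4n}$. Outside $\mathcal B$, every final state therefore has conditional probability at most
$$\left(2^{-n}+2^{-2n}\right)^k\le2\cdot2^{-nk}.$$

\subsection*{A walk among heavy states.}
Let $\mathcal E$ be the set of pairs $(y,\iota)$ such that $y$ is $\Delta$-heavy and $\mu(y)<2^{3\tau-k}\mu([y]_\iota)$. Suppose that $\PP((Y,\iota)\in\mathcal E)\ge\theta$ for a fixed $\theta>0$. We derive a contradiction for large $n$.

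Prune $\mathcal E$ by repeating the following two operations for as long as they remove something.
\begin{itemize}
\item If the involutions still paired with a state $y$ have probability less than $\theta/3$, remove all pairs containing $y$.
\item If the states of an $\iota$-class that are still paired with $\iota$ carry less than a fraction $\theta/3$ of the $\mu$-mass of the class, remove these pairs.
\end{itemize}
Each kind of operation removes probability at most $\theta/3$ in total, so a nonempty set $\mathcal E'$ survives. Every surviving state is paired with a set of involutions of probability at least $\theta/3$. If $(y,\iota)\in\mathcal E'$, then at least $(\theta/3)2^{k-3\tau}$ states of $[y]_\iota$ are paired with $\iota$, by the definition of $\mathcal E$.

Start from a surviving state $y$, and run the following walk for $J$ steps. Choose $\iota$ conditionally on being paired with the current state, and then move to a uniform state of the class among those paired with $\iota$. This walk never leaves the set of $\Delta$-heavy states, which has size at most $2^{nk-\Delta}$.

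Relative to the reference walk from $y$, the law of the involutions has density at most $(3/\theta)^J$. The joint law of the involutions and the states has density at most $(9\cdot2^{3\tau}/\theta^2)^J$. Splitting according to whether $\mathcal B$ occurs, we conclude that
$$1\le\left(\frac3\theta\right)^Jk2^J\zeta^{J/2}+\left(\frac{9\cdot2^{3\tau}}{\theta^2}\right)^J2^{1-\Delta}.$$
The first term tends to $0$ because $\zeta=o(1)$ and $k\le2^n$. The second tends to $0$ because $3\tau J\le0.6\Delta$ and $\Delta/n\to\infty$. This is the desired contradiction.\qed

\begin{thebibliography}{99}

\bibitem{Be} A. Ben-Hamou. Mixing time of a matrix random walk generated by elementary transvections. \emph{Electron. Commun. Probab.} 30 (2025). arXiv:2503.08185.

\bibitem{BS} A. Ben-Hamou and J. Salez. Cutoff for nonbacktracking random walks on sparse random graphs. \emph{Ann. Probab.} 45 (2017), 1752--1770.

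\bibitem{BLPS} N. Berestycki, E. Lubetzky, Y. Peres and A. Sly. Random walks on the random graph. \emph{Ann. Probab.} 46 (2018), 456--490.

\bibitem{BCS} C. Bordenave, P. Caputo and J. Salez. Cutoff at the ``entropic time'' for sparse Markov chains. \emph{Probab. Theory Related Fields} 173 (2019), 261--292.

\bibitem{BH} A. Brodsky and S. Hoory. Simple permutations mix even better. \emph{Random Structures Algorithms} 32 (2008).

\bibitem{CHH} C.-F. Chen, J. Haah, J. Haferkamp, Y. Liu, T. Metger and X. Tan. Incompressibility and spectral gaps of random circuits. arXiv:2406.07478.

\bibitem{Ch} D. Christofides. The asymptotic complexity of matrix reduction over finite fields. arXiv:1406.5826.

\bibitem{Ga} R. G. Gallager. \emph{Information Theory and Reliable Communication}. Wiley, 1968.

\bibitem{Go} W. T. Gowers. An almost $m$-wise independent random permutation of the cube. \emph{Combin. Probab. Comput.} 5 (1996).

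\bibitem{GHP} L. Gretta, W. He and A. Pelecanos. More efficient approximate $k$-wise independent permutations from random reversible circuits via log-Sobolev inequalities. \emph{Proc. SODA} (2025). arXiv:2406.08499.

\bibitem{HO} W. He and R. O'Donnell. Pseudorandom permutations from random reversible circuits. arXiv:2404.14648.

\bibitem{HMMR} S. Hoory, A. Magen, S. Myers and C. Rackoff. Simple permutations mix well. \emph{Theoret. Comput. Sci.} 348 (2005).

\bibitem{KV} V. A. Kaimanovich and A. M. Vershik. Random walks on discrete groups: boundary and entropy. \emph{Ann. Probab.} 11 (1983).

\bibitem{LP} D. A. Levin and Y. Peres. \emph{Markov Chains and Mixing Times}, second edition. American Mathematical Society, 2017.

\bibitem{NN} J. Naor and M. Naor. Small-bias probability spaces: efficient constructions and applications. \emph{SIAM J. Comput.} 22 (1993).

\bibitem{PS} N. Pillai and A. Smith. Mixing on $k$ columns of the transvection walk. arXiv:2605.27212.

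\bibitem{Sa} P. Savick\'y. Complexity and probability of some Boolean formulas. \emph{Combin. Probab. Comput.} 7 (1998).

\end{thebibliography}

\end{document}
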